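# Transonic shocks in divergent nozzles without symmetry: global stability and instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the steady transonic shock in a divergent nozzle with prescribed exit pressure as a solution of the unsteady Euler equations in two and three dimensions. Perturbations need not be radial or irrotational. If the nozzle widens little between the shock and the exit, and an explicit non-trapping condition holds, we prove global nonlinear exponential stability. If the nozzle is long, we prove that the shock is linearly and nonlinearly unstable, for every shock strength. Thus the one-dimensional rule that a shock standing in a divergent section is stable fails in several dimensions.

## 1. Introduction

### 1.1 Previous results

A supersonic stream entering a divergent nozzle with a suitable exit pressure passes through a standing shock. Courant and Friedrichs [2] described this flow and stressed that whether a flow occurs depends on its stability. Three kinds of results are known.

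* **One-dimensional or radial dynamics.** Liu [10] and Xin–Yin [20] proved, under smallness assumptions, that the shock is stable in a divergent section and unstable in a convergent one. For isentropic flow, Rauch–Xie–Xin [17] proved exponential stability in a divergent nozzle for *every* shock strength and *every* length. Recent extensions are due to Ohnawa–Suzuki [15] and Qu–Wang–Yu–Zhang [16].
* **Steady multidimensional perturbations.** Structural stability of radial shocks in three dimensions was proved by Liu–Xu–Yuan [9] under a spectral condition, and without it by Weng–Xin [19] and Weng [18].
* **Unsteady multidimensional perturbations.** Majda [12] and Métivier [14] proved short-time persistence of shocks. Short-time persistence of a normal shock meeting a wall was studied by Yuan [21] and, for potential flow, by Fang–Xiang–Xiao [4] and Fang–Huang–Xiang–Xiao [3]. Ginsberg–Rodnianski [6] obtained long-time results for the irrotational model in free space.

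To my knowledge, neither long-time stability nor instability of the shock in a divergent nozzle was known for non-symmetric perturbations. We show that both occur.

### 1.2 Setting

Fix $\gamma>1$. We treat together the full Euler system for an ideal polytropic gas and the isentropic system with $p=\rho^\gamma$. The nozzle is $\{r_{\rm in}<r<r_e\}\times\Sigma$, of one of three types:

* **W2**, a plane wedge: $\Sigma=\{0<\theta<\theta_0\}$, $m=1$.
* **W3**, a three-dimensional nozzle with two diverging and two parallel walls: $\Sigma=(0,\theta_0)\times(0,H)$, $m=1$.
* **C**, a cone in $\mathbb R^3$: $\Sigma$ is $S^2$ or a Lipschitz domain in it, $m=2$.

The nozzle has *flat walls* if it is W2, W3, or a cone over $S^2$ or over a chamber of a finite reflection group (for example a hemisphere or an octant).

The steady flow is radial and outward, supersonic for $r_{\rm in}\le r<1$, and subsonic behind a shock at $r=1$. Write $\rho,U,c$ and $M=U/c$ for the density, speed, sound speed and Mach number behind the shock. The entropy, $r^m\rho U$ and $U^2/2+c^2/(\gamma-1)$ are constant there, so
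$$U'=-\frac{mU}{r(1-M^2)}.\tag{1.1}$$
This flow exists for all $r\ge1$. We keep it fixed and vary $r_e$. A subscript $0$ on $U$ or $M$ means the value at $r=1+$.

We prescribe the steady state at the inlet, the steady pressure at the exit, and the slip condition on the walls. The perturbed shock is $r=1+\zeta(t,\cdot)$, and $w$ denotes the perturbation of the flow on either side of it.

For flat walls, initial data are *admissible* if they are smooth on each side of the shock, remain so after reflection in the walls, and satisfy the compatibility conditions of all orders at the inlet, shock and exit. All small smooth perturbations supported away from the boundary and the shock are admissible.

### 1.3 Results

The non-trapping condition is
$$m(\gamma+1)M_0^2-2(1-M_0^2)^2\ \begin{cases}\neq0&\text{for W2 and C},\\ >0&\text{for W3}.\end{cases}\tag{NT}$$
For W2 and C it excludes at most one shock strength. For the full system with $\gamma=1.4$, the excluded upstream Mach numbers are about $1.92$ and $2.77$ respectively. For W3 it then allows upstream Mach numbers up to about $1.92$.

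**Theorem 1 (global stability).** *Assume flat walls and (NT). There is $L_0>0$, independent of the size of $\Sigma$, such that for each $r_e\in(1,1+L_0]$ there are $s,\delta,\varepsilon_0,C>0$ with the following property. Admissible data with $\|(w,\zeta)(0)\|_{H^s}=\varepsilon\le\varepsilon_0$ generate a unique global solution, smooth on each side of a single shock. The upstream flow is steady after a finite time, and*
$$\|w(t)\|_{C^1}+\|\zeta(t)\|_{C^2}\le C\varepsilon e^{-\delta t}.$$

By scaling, this covers nozzles of any fixed length and width that diverge slowly enough.

**Theorem 2 (linear instability).** *For every $\gamma>1$ and every shock strength there is $l_0$ with the following property. Let $l(l+m-1)$, with $l\ge l_0$, be a Neumann eigenvalue of $\Sigma$ (of $(0,\theta_0)$ for W3). There are $\omega_l,\alpha_l>0$ such that, for all large $r_e$, the linearized problem has a solution in this angular mode proportional to $e^{\tau t}$, with*
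$$\operatorname{Re}\tau=\frac{\alpha_l+o(1)}{r_e},\qquad \operatorname{Im}\tau=\omega_l+O(1/r_e).$$

This holds for every nozzle above, including circular cones. The number of unstable modes tends to infinity with $r_e$.

**Theorem 3 (nonlinear instability).** *Assume flat walls. For every shock strength and all large $r_e$ there is a solution on $(-\infty,0]$ that is admissible at each time, has $\zeta(0)\not\equiv0$, and tends exponentially to the steady flow in every $H^s$ as $t\to-\infty$. Hence data that are arbitrarily small in any $H^s$ can move the shock by a fixed distance.*

In the isentropic case these same flows are exponentially stable under radial perturbations, by [17].

The thresholds on $r_e$ are not computed. Intermediate lengths, stability when (NT) fails, and the nonlinear problem with curved walls remain open.

**Ideas and credit.** The reduction to a forced wave equation is a version of Goldstein's splitting [7]. The instability is a feedback: sound moves the shock, the shock emits vorticity and entropy, and these radiate sound as they decelerate. Such cycles are known in the physics literature [5, 13]. We prove that the gain exceeds one by a saddle-point computation. The stability proof uses a Morawetz-type multiplier and the familiar interpolation between a decaying low norm and a growing high norm. Theorem 3 follows Grenier's method [8]. The facts quoted from the local theory of shocks are stated in §5.1.

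## 2. The linearized problem

Let $\tilde p,\tilde\rho,\tilde u$ be the downstream perturbations. Put
$$P=\tilde p/\rho,\qquad q=\tilde u_r/U,\qquad \sigma=P/c^2-\tilde\rho/\rho,\qquad h=c^2/(\gamma-1).$$
Let $v$ be the tangential velocity, regarded as a one-form on $\Sigma$. With $D=\partial_t+U\partial_r$, the linearized full system is
$$D(P/c^2)+Uq_r+\operatorname{div}v=0,\quad D(U^2q+h\sigma)+UP_r=0,\quad Dv+dP=0,\quad D\sigma=0 .$$

Take the upstream flow to be steady, with speed $U_-$ at $r=1$. Set
$$\nu=U_0/U_-\in(0,1),\qquad a=mU_0,\qquad \Psi=(U_--U_0)\zeta .$$
The jump conditions for tangential velocity, mass, normal momentum and energy linearize to
$$v=d\Psi,\quad U^2(P/c^2+q-\sigma)=\nu\Psi_t,\quad P+U^2q=-a\Psi-\nu\Psi_t,\quad P+U^2q+h\sigma=-\Psi_t .$$
The term $a\Psi$ comes from the jump of $(p+\rho U^2)'=-m\rho U^2/r$. In the isentropic model, $\sigma=0$ and the last condition is absent.

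### 2.1 Modes

Let $\mathsf Y$ be a Neumann eigenfunction of the tangential Laplacian at radius $r$, with eigenvalue
$$k^2=\lambda/r^2+\kappa^2 .$$
Here $\kappa=0$ except for W3. Take $P,q,\sigma$ proportional to $e^{\tau t}\mathsf Y$, and $v=\psi(r)e^{\tau t}d\mathsf Y$. Then $\psi(1)$ is the amplitude of $\Psi$. Writing $D=\tau+U\partial_r$ and allowing sources, we obtain
$$\begin{aligned}D(P/c^2)+Uq'-k^2\psi&=f_1,& D(U^2q+h\sigma)+UP'&=f_2,\\ D\psi+P&=f_3,& D\sigma&=f_4.\end{aligned}\tag{2.1}$$
The boundary conditions are $P(r_e)=0$ and, at $r=1$,
$$\begin{aligned}(1-M^2)P&=-(a_1+2b\tau)\psi+g_1,\\ P+U^2q&=-(a+\nu\tau)\psi+g_2,\\ h\sigma&=(a-(1-\nu)\tau)\psi+g_3 .\end{aligned}\tag{2.2}$$
For $k=0$, $\psi$ is an auxiliary unknown defined by these equations.

For the full system, $\nu=(\gamma+1)M_0^2/(2+(\gamma-1)M_0^2)$, which gives
$$a_1=(1+(\gamma-1)M_0^2)a,\qquad b=M_0^2.$$
The isentropic problem also has the form (2.1)–(2.2), with $a_1=a$, $b=\nu$ and $h\equiv1$. There $\sigma$ is redefined as an auxiliary unknown, which does not affect the others.

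In both models
$$d_0:=2b-M_0^2-\nu(1-M_0^2)>0.\tag{2.3}$$
For the full system this is the inequality $2\gamma M_0^2>\gamma-1$, valid behind every shock. For the isentropic system it follows from $M_0^2/\nu=U_0U_-/c^2=[p]/([\rho]c^2)<1$.

Call $\tau$ an *eigenvalue* if the problem with $f=g=0$ has a nonzero solution for some mode. Equivalently, the solution of (2.1)–(2.2) with zero sources and $\psi(1)=1$ has $P(r_e)=0$. For other $\tau$ the problem is uniquely solvable, holomorphically in $\tau$.

### 2.2 A scalar equation

Define $x,\varphi,S$, all vanishing at $r=1$, by
$$dx=\frac{c\,dr}{c^2-U^2},\qquad d\varphi=M\,dx,\qquad dS=\frac{dx}{M}=\frac{dr}{U(1-M^2)} .$$
Then $d(S-\varphi)=dr/U$. Put
$$X=x(r_e),\qquad \mu=\frac1{Uc},\qquad V=(c^2-U^2)k^2,\qquad \mathcal Hy=(\mu y_x)_x-\mu(\tau^2+V)y .$$

The quantity $\Xi=P+U^2q+h\sigma+\tau\psi$ satisfies
$$D\Xi=f_2+\tau f_3,\qquad \Xi(1)=g_2+g_3.\tag{2.4}$$
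With zero sources, therefore,
$$P=-D\psi,\qquad U^2q=U\psi'-h\sigma,\qquad \sigma=\sigma_0e^{-\tau(S-\varphi)} .$$
Substitute these into the first equation of (2.1) and set $\psi=e^{\tau\varphi}y$. The result is
$$\mathcal Hy=\sigma_0\,G\,e^{-\tau S},\qquad G\,dx=\Big[\Big(\frac h{U^2}\Big)'-\frac{\tau h}{U^3}\Big]dr.\tag{2.5}$$
Since $(1-M^2)P=-e^{\tau\varphi}(My_x+\tau y)$, the boundary conditions become
$$\begin{aligned}&My_x+\tau y=(a_1+2b\tau)y,\quad h\sigma_0=(a-(1-\nu)\tau)y&&\text{at }x=0,\\ &My_x+\tau y=0&&\text{at }x=X.\end{aligned}\tag{2.6}$$

## 3. Short nozzles: a spectral gap

Let $L=r_e-1$ and $N=|\tau|+k(1)$.

**Proposition 4.** *Assume (NT). There is $L_0$ such that for each $L\in(0,L_0]$ there is $\delta>0$ with no eigenvalues in $\operatorname{Re}\tau\ge-\delta$. Moreover, for each $K$, uniformly over modes and over $-\delta\le\operatorname{Re}\tau\le K$,*
$$\|(P,q,\psi,\sigma)\|_{L^2}+|\psi(1)|\le C_{L,K}(1+N)^3(\|f\|_{C^1}+|g|).\tag{3.1}$$

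*Proof.* Unlabelled constants are independent of $L$ and of the frequency. The normalized frequencies $(\tau,\sqrt\lambda,\kappa)/N$ lie in a compact set. Let $\mathcal Z$ be the subset on which $\operatorname{Re}\tau=0$ and $|\tau|^2\ge V|_{r=1}$.

**Step 1: large $N$, near $\mathcal Z$.** On a small neighbourhood of $\mathcal Z$, for small $L$, the quantities
$$-\operatorname{Re}(\tau^2),\qquad |\tau^2-U^2k^2|,\qquad |\nu\tau^2-U^2k^2|$$
are comparable to $N^2$. Assume $\varrho:=\operatorname{Re}\tau\ge-\delta\ge-1$.

By (2.4), the sources add errors to (2.5)–(2.6) of size at most
$$\mathfrak d=C_{L,K}N^2(\|f\|_{C^1}+|g|)$$
when $\varrho\le K$. With zero sources, $\mathfrak d=0$ and no upper bound on $\varrho$ is needed.

Remove the convected wave by setting
$$y_p=-\frac{\tau h\,\sigma_0}{\tau^2-U^2k^2}\,e^{-\tau S},\qquad z=\mu^{1/2}(y-y_p).$$
The leading terms cancel in the next two expressions:
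$$\mathcal Hy_p-\sigma_0Ge^{-\tau S}=O(|\sigma_0|),\qquad M(y_p)_x+\tau y_p=O(|\sigma_0|/N).$$
At $x=0$, (2.6) gives
$$y-y_p=\Big(\frac{\nu\tau^2-U^2k^2}{\tau^2-U^2k^2}+O(1/N)\Big)y+O(\mathfrak d).$$
Put $\mathfrak b=|z(0)|+|z(X)|$. Then $|y(0)|+|\sigma_0|/N\le C(\mathfrak b+\mathfrak d)$, and
$$z_{xx}=(\tau^2+V)z+F,\qquad |F|\le C(N\mathfrak b+|z|)+C\mathfrak d,\tag{3.2}$$
$$z_x(0)=\tau\mathcal Yz(0)+O(\mathfrak b+\mathfrak d),\qquad z_x(X)=-\frac{\tau}{M}z(X)+O(\mathfrak b+\mathfrak d).$$
For the bound on $F$, note that the sources contribute only $O(|g|)$ to $\sigma_0$ once $z(0)$ is given. The coefficient $\mathcal Y$ is
$$\mathcal Y=\frac1{M}\Big(2b\,\frac{\tau^2-U^2k^2}{\nu\tau^2-U^2k^2}-1\Big)\Big|_{r=1}.$$
On $\mathcal Z$ we have $|\tau|^2\ge U^2k^2(1-M^2)/M^2$, so the quotient here is at least $1/(M_0^2+\nu(1-M_0^2))$. By (2.3), $\operatorname{Re}\mathcal Y$ is bounded below by a positive constant near $\mathcal Z$.

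With $L^2(0,X)$ norms, let $I=\|z_x\|^2+N^2\|z\|^2$. Multiply (3.2) by $\bar\tau\bar z$, integrate, and take real parts:
$$\varrho\int\big(|z_x|^2+(|\tau|^2+V)|z|^2\big)=\operatorname{Re}\Big(\bar\tau\,[z_x\bar z]_0^X-\bar\tau\int F\bar z\Big).$$
Both boundary terms are dissipative, so for large $N$
$$|\varrho|I+N^2\mathfrak b^2\le C\mathcal R,\qquad \mathcal R:=\delta I+\mathfrak d^2+\|F\|\sqrt I.\tag{3.3}$$

Next let $E=|z_x|^2-(\operatorname{Re}(\tau^2)+V)|z|^2$. Then
$$E_x=-V_x|z|^2+2\operatorname{Re}\big((2i\varrho\operatorname{Im}\tau\,z+F)\bar z_x\big).$$
By (3.3), the endpoint values of $E$ and the $L^1$ norm of the last term are $O(\mathcal R)$. By (1.1), for $k\neq0$,
$$\frac{rV'}{V}=\frac{m(\gamma+1)M^2}{(1-M^2)^2}-\frac{2\lambda}{r^2k^2}.$$
So (NT) implies, for small $L$, that $V_x$ has one sign and $V\le C|V_x|$. Integrating $E_x$ gives first $\int|V_x||z|^2\le C\mathcal R$, and then $\sup|E|\le C\mathcal R$. Hence
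$$I\le C\int(E+V|z|^2)\le C\mathcal R .$$

Finally, $\|F\|\le C(\sqrt X+1/N)(I+N^2\mathfrak b^2)^{1/2}+C\mathfrak d$. For small $\delta$, $L$ and $1/N$ we can absorb terms and obtain $I+N^2\mathfrak b^2\le C\mathfrak d^2$. This excludes eigenvalues and proves (3.1) in this region.

**Step 2: frozen coefficients.** Freeze the coefficients at $r=1$ and set $a=a_1=0$, $f=g=0$. Suppose $\operatorname{Re}\tau\ge0$ and $N>0$. Let $R=\sqrt{\tau^2+V}$ be the principal root, extended continuously from $\operatorname{Re}\tau>0$. Then $\operatorname{Re}R\ge\operatorname{Re}\tau$ and $\operatorname{Re}(R\bar\tau)\ge0$. Also $\operatorname{Re}R=0$ only on $\mathcal Z$.

The function $\hat P=e^{-\tau\varphi}P$ satisfies $\hat P_{xx}=R^2\hat P$. At $r=1$, equations (2.1)–(2.2) give
$$(1-M^2)UP'=\tau(1+M^2)P+(\nu\tau^2-U^2k^2)\psi .$$
Hence, when $\psi(1)=1$,
$$(\hat P,\hat P_x)|_{x=0}=-\frac{(2bM\tau,\ M^2R^2+d_0\tau^2)}{M(1-M^2)}.$$
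Therefore $\hat P(x)$ is a nonzero multiple of
$$\frac{\Delta_+e^{Rx}-\Delta_-e^{-Rx}}{2R},\qquad \Delta_\pm=M^2R^2\pm2bM\tau R+d_0\tau^2.\tag{3.4}$$
The roots of $M^2\xi^2+2bM\xi+d_0$ have negative real part, whereas $\operatorname{Re}(R/\tau)\ge0$. Thus $\Delta_+\ne0$; this is also clear for $\tau=0$. Moreover,
$$|\Delta_+|^2-|\Delta_-|^2=8bM(M^2|R|^2+d_0|\tau|^2)\operatorname{Re}(R\bar\tau)\ge0 .$$

It follows that (3.4) does not vanish for $x>0$. This is immediate if $\operatorname{Re}R>0$. If $R$ is imaginary and nonzero, then $\operatorname{Re}(R\bar\tau)>0$, so $|\Delta_+|>|\Delta_-|$. If $R=0$, then $\tau$ is imaginary and nonzero, and (3.4) equals $\tau(2bM+d_0\tau x)\neq0$.

**Step 3: large $LN$, away from $\mathcal Z$.** In the unknown $Y=(P,q,N\psi,\sigma)$, system (2.1) reads
$$Y_x=\mathbb AY+O(|Y|+|f|),$$
where $\mathbb A$ is homogeneous of degree one in the frequency. Its eigenvalues are $\beta_\pm=M\tau\pm R$ and $\beta_0=-\tau(1/M-M)$.

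The eigenvalue $\beta_0$ has two independent eigenvectors, and these span all eigenvectors with $P=0$. For $\operatorname{Re}\tau\ge0$ and away from $\mathcal Z$, we have $\operatorname{Re}\beta_+\ge N/C$ and $\operatorname{Re}\beta_-\le-N/C$.

Cover the relevant normalized frequencies by finitely many small sets. On each, choose coordinates $Y\leftrightarrow(Y_+,Y_-)$, smooth in $x$, that separate $\beta_+$ from the other eigenvalues. For $\operatorname{Re}\tau\ge-1$ we can arrange that the second block has Hermitian part at most $C$. Near a frequency with $\operatorname{Re}\tau>0$, use a Lyapunov norm. Near one with $\operatorname{Re}\tau=0$, diagonalize, which is possible because $\beta_-\ne\beta_0$ there.

Since $\Delta_+\neq0$, the shock conditions give $|Y_-(0)|\le C(|Y_+(0)|+|g|)$ for large $N$. Since the $\beta_+$ eigenvector has $P\ne0$, the exit condition gives $|Y_+(X)|\le C|Y_-(X)|$.

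Integrate $Y_+$ backward and $Y_-$ forward:
$$|Y_+(x)|\le Ce^{-N(X-x)/C}\sup|Y_-|+CL\sup(|Y|+|f|),$$
$$\sup|Y_-|\le C(|Y_+(0)|+|g|)+CL\sup(|Y|+|f|).$$
If $L$ is small and $LN\ge n_0$, for a large constant $n_0$, these yield $\sup|Y|\le C(\sup|f|+|g|)$.

**Step 4: $LN\le n_0$.** Use the variable $(r-1)/L\in[0,1]$, the unknowns $(LP,Lq,\psi,L\sigma)$, and the parameters $L$, $\tilde\tau=L\tau$, $L^2\lambda$, $L^2\kappa^2$. Put $\tilde k=Lk(1)$.

The rescaled problem is smooth in these parameters up to $L=0$, where it is the frozen problem. Let $\mathcal E=LP(r_e)$ for the solution with zero sources and $\psi(1)=1$. Taylor expansion at the origin gives
$$(1-M_0^2)\,\mathcal E=-(a_1L+2b\tilde\tau+U_0\tilde k^2)+O\big((L+|\tilde\tau|+\tilde k^2)^2\big).$$
For $\operatorname{Re}\tilde\tau\ge0$, the linear part has modulus at least $(L+|\tilde\tau|+\tilde k^2)/C$. So $\mathcal E\ne0$ in a fixed neighbourhood of the origin when $L>0$.

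On the rest of the compact set $\{|\tilde\tau|+\tilde k\le n_0,\ \operatorname{Re}\tilde\tau\ge0\}$, Step 2 and continuity give $\mathcal E\neq0$ for small $L$.

Now fix $L$. Only finitely many modes, and a compact set of $\tau$, occur in Step 4. Decreasing $\delta$ completes the proof. ∎

## 4. Long nozzles: proof of Theorem 2

Take $\kappa=0$ and $\lambda=l(l+m-1)$. Let $y$ solve (2.5) on $[1,\infty)$ with the shock conditions in (2.6) and $y|_{r=1}=1$. Thus $h(1)\sigma_0=a-(1-\nu)\tau$. We must find zeros of $(My_x+\tau y)(X)$ with $\operatorname{Re}\tau>0$.

### 4.1 The flow at infinity

We have
$$\rho=\rho_\infty\Big(1-\frac{(\gamma-1)U^2}{2c_\infty^2}\Big)^{1/(\gamma-1)},\qquad r^m\rho U=\upsilon\rho_\infty,$$
with a constant $\upsilon>0$. So $U=\upsilon r^{-m}(1+O(r^{-2m}))$ is holomorphic near $r=\infty$.

**Lemma 5.** *For large $r$ with $\operatorname{Re}r>0$, we have $S=s_0r^{m+1}+S_1(r)$, where*
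$$S_1=s_1\log r+O(1)\quad(m=1),\qquad S_1=-s_1+O(1/r)\quad(m=2),$$
*and $s_0,s_1>0$.*

*Proof.* We have $S'=\upsilon^{-1}r^m(1+M^2/2+O(M^4))$, and $r^{2m}M^2$ has a positive limit. This proves everything except the sign of $s_1$ for $m=2$.

In that case put $\xi=1/U$ and $\xi_0=1/U_0$. By (1.1), $dS=r\,d\xi/2$. Also $r=(\upsilon\xi)^{1/2}J$, where
$$J=(\rho_\infty/\rho)^{1/2}=\big(1+\tfrac{\gamma-1}2M^2\big)^{1/(2\gamma-2)}\le e^{1/4}.$$
Since $J$ is a convex function of $U^2$, we have $J-1\le(e^{1/4}-1)(\xi_0/\xi)^2$. Hence
$$-s_1=\frac{\sqrt\upsilon}2\Big(-\frac23\xi_0^{3/2}+\int_{\xi_0}^\infty\xi^{1/2}(J-1)\,d\xi\Big)\le\sqrt\upsilon\,\xi_0^{3/2}\Big(e^{1/4}-\frac43\Big)<0.\qquad∎$$

With $\Theta=r\,d/dr$, the equation $\mathcal Hu=0$ is
$$\Theta^2u+(m-1+O(r^{-2m}))\Theta u=\mathcal Vu,\qquad \mathcal V=\frac{\lambda+\tau^2r^2/(c^2-U^2)}{1-M^2}.\tag{4.1}$$
For $n=|u|+|\Theta u|/(l+|\tau r|)$, it gives the crude bound
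$$|d\log n|\le C(l+|\tau r|)\,|dr|/|r|\tag{4.2}$$
along real or complex paths.

### 4.2 The far-field sound wave

Let $\langle y,u\rangle=\mu(y_xu-yu_x)$. For $\operatorname{Re}\tau>0$ and $\mathcal Hu=0$, define
$$\Lambda(u)=\lim_{r\to\infty}\langle y,u\rangle=\langle y,u\rangle|_{r=1}+\sigma_0\int_{r=1}^\infty Ge^{-\tau S}u\,dx .\tag{4.3}$$
Let $y_\infty$ be the unique solution of $\mathcal Hy_\infty=0$ with $\langle y_\infty,u\rangle=\Lambda(u)$ for all such $u$.

Put $\vartheta=\pi/(2m+2)$. For large $r_\circ$, let $\Gamma(r_\circ)$ be the contour that follows:

1. the real interval $[1,r_\circ]$;
2. the spiral $r_\circ e^{(1-i)\theta}$, $0\le\theta\le\vartheta$;
3. the ray $\arg r=-\vartheta$ to infinity.

For $0<\arg\tau<\pi/2$, Lemma 5 and (4.2) let us move the integral in (4.3) to $\Gamma(r_\circ)$. This continues $y_\infty$ holomorphically in $\tau$ across the positive imaginary axis, independently of $r_\circ$.

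For $\tau=i\omega$ the equation $\mathcal Hu=0$ is real. So the flux
$$\mathcal F(\omega)=\operatorname{Im}\big(\mu\,(y_\infty)_x\,\overline{y_\infty}\big)$$
is independent of $x$. Define the interval
$$\mathcal I_l=\frac{[1,\,1+8\pi/s_1]}{\log l}\quad(m=1),\qquad \mathcal I_l=[1,\,1+8\pi/s_1]\quad(m=2).$$

**Lemma 6.** *For large $l$, we have $y_\infty\not\equiv0$ for all $\omega\in\mathcal I_l$, and $\mathcal F$ takes both signs on $\mathcal I_l$.*

*Proof.* Let $\tau=i\omega$. All asymptotics are as $l\to\infty$, uniformly for $\omega\in\mathcal I_l$. Define the saddle radius $r_*$ by
$$(m+1)s_0\,\omega\,r_*^{m+1}=l .$$
Then $r_*\to\infty$, $lr_*^{-2m}\to0$ and $\omega^2r_*^2/l\to0$. For $r=r_*te^{-i\theta}$ on our contours, Lemma 5 gives
$$|e^{-\tau S}|\le C\exp\Big(-\frac{l\,t^{m+1}}{m+1}\sin\big((m+1)\theta\big)\Big).\tag{4.4}$$
Let $A\ge e^2$ be a large constant. We evaluate $\Lambda$ on two real solutions.

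*A growing solution.* Fix a large radius $r_2$, and define $u_1$ by $u_1(r_2)=1$, $\Theta u_1(r_2)=l$. By (4.1), $Z=\Theta u_1/u_1-l$ satisfies
$$\Theta Z=-(2l+O(1)+Z)Z+O(l^2|r|^{-2m}+\omega^2|r|^2).$$
Every point between the real axis and $\Gamma(r_2)$ is reached from $r_2$ by following the spiral and then moving radially outward. On such a path, as long as $|Z|\le l/4$,
$$\frac{d|Z|}{d\log|r|}\le-l|Z|+C(l^2|r|^{-2m}+\omega^2|r|^2).$$
Thus
$$|Z|\le C(l|r|^{-2m}+\omega^2|r|^2/l),$$
with $C$ independent of $r_2$. If $r_2$ is large, the bound $|Z|\le l/4$ therefore persists up to $|r|=Ar_*$.

Moreover $Z=o(1)$ for $r_*/A\le|r|\le Ar_*$. In that range
$$u_1(r)=u_1(r_*)\,(r/r_*)^l\,(1+o(1)),\qquad u_1(r_*)\ge(r_*/r_2)^{l/2}.$$
Also $G\,dx=-i\omega h_\infty\upsilon^{-3}r^{3m}(1+o(1))\,dr$ there. So the segment $r=r_*te^{-i\vartheta}$, $1/A\le t\le A$, of $\Gamma(r_2)$ contributes to $\Lambda(u_1)$ the amount
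$$-i\omega\sigma_0\frac{h_\infty}{\upsilon^{3}}\,r_*^{3m+1}u_1(r_*)\,e^{-i(l+3m+1)\vartheta-i\omega S_1(r_*)}\int_{1/A}^At^{l+3m}e^{-lt^{m+1}/(m+1)}dt\;(1+o(1)).\tag{4.5}$$
The integrand is positive, and the integral is at least $C^{-1}l^{-1/2}e^{-l/2}$.

All other contributions are $O(l^Ce^{-l}u_1(r_*))$, for the following reasons.

* On $[1,r_2]$, including the boundary term, (4.2) gives the bound $e^{Cl}$. But $u_1(r_*)$ grows faster than any exponential in $l$.
* For $r_2\le|r|\le r_*/A$, the bound $|Z|\le l/4$ gives $|u_1|\le2A^{-l/2}u_1(r_*)$.
* For $t\ge A$, (4.2) gives $|u_1|\le Ce^{Clt}u_1(r_*)$. For large $A$ this is dominated by (4.4).

Hence $\Lambda(u_1)$ is given by (4.5).

*A decaying solution.* Define $u_2$ by $u_2(1)=1$, $u_2(Ar_*)=0$. On $[1,Ar_*]$ we have $\mathcal V\ge l^2/2$. So $u_2$ is positive and decreasing, and $|\mu(u_2)_x|$ is decreasing.

The function $Z_2=-\Theta u_2/u_2$ satisfies $\Theta Z_2=Z_2^2+O(Z_2)-\mathcal V$ and tends to $+\infty$ at $Ar_*$. Backward comparison gives $Z_2\ge c_1l$ for some $c_1>0$. Thus $u_2\le r^{-c_1l}$. By the mean value theorem on $[2,3]$ and monotonicity, $|\mu(u_2)_x|\le C2^{-c_1l}$ at $r=Ar_*$.

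Now use the contour $\Gamma(Ar_*)$. Its real part contributes $O(\int_1^\infty r^{3m-c_1l}dr)=o(1)$. On the spiral, (4.2) allows growth $e^{Cl\theta}$, while (4.4) gives decay $e^{-(2/\pi)A^{m+1}l\theta}$. For large $A$ the decay wins, and the same holds on the ray. These parts contribute $O(l^C2^{-c_1l})$. Since $y_x=O(1)$ at the shock,
$$\Lambda(u_2)=-\mu(u_2)_x|_{r=1}+O(1),\qquad -\mu(u_2)_x|_{r=1}\ge l/C.$$
In particular $y_\infty\not\equiv0$ and $\arg\Lambda(u_2)=o(1)$.

*The flux.* The Wronskian $\langle u_1,u_2\rangle$ is positive, as one sees at $r_2$. Expanding $y_\infty$ in the basis $u_1,u_2$ gives
$$\mathcal F=\operatorname{Im}\big(\Lambda(u_1)\overline{\Lambda(u_2)}\big)/\langle u_1,u_2\rangle .$$
By (4.5), the argument of $\Lambda(u_1)\overline{\Lambda(u_2)}$ is
$$\theta_l+\arg(a-i(1-\nu)\omega)-\omega S_1(r_*)+o(1),$$
where $\theta_l$ does not depend on $\omega$. The second term lies in $(-\pi/2,0)$. The third equals $-\frac12s_1\omega\log l+o(1)$ if $m=1$, and $s_1\omega+o(1)$ if $m=2$. In both cases the total varies by more than $3\pi$ across $\mathcal I_l$. So $\mathcal F$ takes both signs. ∎

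### 4.3 Unstable eigenvalues

Fix a large $l$. The function $z=\mu^{1/2}y_\infty$ solves $z_{xx}=(\tau^2+O(x^{-2}))z$. For $\tau=i\omega$ it therefore satisfies
$$z=C_+e^{i\omega x}+C_-e^{-i\omega x}+o(1),$$
with the corresponding formula for $z_x$. The coefficients are continuous in $\omega$, and $\mathcal F=\omega(|C_+|^2-|C_-|^2)$.

By Lemma 6 and continuity, there is $\omega=\omega_l$ with
$$0<|C_+|<|C_-| .$$
That is, the outgoing wave is stronger than the incoming one.

Now put $\tau=i\omega+\xi/X$, with $\xi$ in a compact subset of $\{\operatorname{Re}\xi>0\}$, and let $X\to\infty$. On $[0,X]$ the factors $e^{\pm\tau x}$ are bounded and the potential is integrable. Variation of constants and dominated convergence give, uniformly in $\xi$,
$$z(X)=C_+e^{\tau X}+C_-e^{-\tau X}+o(1),\qquad z_x(X)=O(1).$$

To compare $y$ with $y_\infty$, let $\mathcal Hu=0$, where $\mu^{1/2}u$ has unit Cauchy data at $X$. Then $|\mu^{1/2}u|\le Ce^{(x-X)\operatorname{Re}\tau}$ for $x\ge X$. Since $S\ge x^2/C$ for large $x$, (4.3) gives
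$$\langle y-y_\infty,u\rangle(X)=-\sigma_0\int_X^\infty Ge^{-\tau S}u\,dx=O(e^{-X/C}).$$
So the Cauchy data of $\mu^{1/2}(y-y_\infty)$ at $X$ tend to zero. As $M(r_e)\to0$, we conclude that
$$\mu^{1/2}(My_x+\tau y)(X)=i\omega\big(C_+e^{i\omega X+\xi}+C_-e^{-i\omega X-\xi}\big)+o(1).$$

The bracket has a simple zero with $\operatorname{Re}\xi=\frac12\log|C_-/C_+|>0$ and $|\operatorname{Im}\xi|\le\pi/2$. On small circles about this zero, its modulus is bounded below independently of $X$. By Rouché's theorem, the left side has a zero at distance $o(1)$ from it. Since $X\sim r_e/c_\infty$, Theorem 2 follows. ∎

## 5. The nonlinear problem

### 5.1 Formulation and the local theory

Reflect across the walls, taking the normal velocity odd and all other quantities even. This replaces $\Sigma$ by a closed manifold $\hat\Sigma$, which is a circle, a flat torus or $S^2$. Uniqueness preserves the symmetry, and hence the slip condition.

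Straighten the front by writing the physical radius as $r+\zeta\,(r_e-r)/L$, for $1\le r\le r_e$. Let $w$ be the flow minus the smoothly extended steady subsonic flow, both evaluated at the physical point. Put
$$Z=(w,\zeta),\qquad W=(w,\zeta,\partial_t\zeta,d\zeta).$$

When the upstream flow is steady, the jump conditions give $w|_{r=1}$ as a smooth function of $(\zeta,\partial_t\zeta,d\zeta)$. The problem becomes
$$\mathcal L_Ww=0,\qquad BZ=Q(W)\ \text{ at }r=1.\tag{5.1}$$
Here:

* $\mathcal L_A$ is $\partial_t$ plus a first-order spatial operator whose coefficients are smooth functions of position and of $A$;
* $B$ is linear, and $Q$ vanishes to second order;
* the pressure component of $w$ vanishes at $r_e$, which is understood throughout.

The pair $(\mathcal L_0,B)$ is the linear problem of §2.

Given $T$, cut $(-\infty,T]$ into unit intervals $I$ with right endpoints $t_I$. Write $H^s(I)$ and $C^1(I)$ for space-time norms over $I$. Set
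$$\|f\|_s^2=\sum_Ie^{-2Kt_I}\|f\|^2_{H^s(I)} .$$
Define $|g|_s$ in the same way on $r=1$, and put $[Z]_s=\|W\|_s+|W|_s$. A function *vanishes in the past* if it is zero for all sufficiently negative $t$.

The system is symmetrizable with constant multiplicities, and the boundaries are noncharacteristic. The shocks of both models are uniformly stable in Majda's sense [12], [1, Ch. 15]. The exit condition is strictly dissipative: when $P=0$, the outward energy flux is $U$ times the energy density. We may therefore use the following standard results [11], [12], [14, §§2–4], [1, Chs. 9, 11, 12]. By finite propagation speed, they apply to each boundary separately.

**(F1) Linear theory.** There are $K_0,\varepsilon_*>0$ with the following property. Let $K\ge K_0$, and let $A$ be smooth with $\|A\|_{C^1}\le\varepsilon_*$. For smooth $f,g$ vanishing in the past, the problem $\mathcal L_Aw=f$, $BZ=g$ on $(-\infty,T]$ has a unique smooth solution vanishing in the past. It satisfies
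$$[Z]_0\le C(\|f\|_0+|g|_0),$$
with $C$ independent of $T$ and $A$.

**(F2) Local nonlinear theory.** Small admissible data have a unique local smooth solution. A solution that is smooth, or of class $H^s$ with $s\ge5$, continues in that class as long as $W$ stays small in $C^1$ on both sides. Given $T$ and $s$, there is $s'$ such that data of small size $\varepsilon$ in $H^{s'}$ give a solution on $[0,T]$ with $W=O(\varepsilon)$ in $H^s$.

Fix $K>2K_0$. The point of the next lemma is that **$K$ does not depend on $s$**.

**Lemma 7.** *For $s\ge4$ there are $\varepsilon_s,C_s>0$ such that, if $\|A\|_{C^1}\le\varepsilon_s$, every smooth $Z$ vanishing in the past satisfies*
$$[Z]_s^2\le C_s\Big(\|\mathcal L_Aw\|_s^2+|BZ|_s^2+\sum_Ie^{-2Kt_I}\|w\|_{C^1(I)}^2\|A\|_{H^s(I)}^2\Big).$$

*Proof.* Let $\mathcal T$ be a product of at most $s$ operators, each being $\partial_t$ or a Lie derivative along a translation or rotation of $\hat\Sigma$. These span all tangential derivatives. They commute exactly with $\mathcal L_0$, $B$ and the exit condition.

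By the Moser inequalities, the $L^2(I)$ norm of $[\mathcal T,\mathcal L_A-\mathcal L_0]w$ is at most
$$C_s\big(\|A\|_{C^1}\|w\|_{H^s(I)}+\|w\|_{C^1(I)}\|A\|_{H^s(I)}\big).$$
The same bound holds for $\|(\mathcal L_A-\mathcal L_0)w\|_{H^{s-1}(I)}$.

Apply (F1) to $\mathcal TZ$ to bound the tangential derivatives. The coefficient of $\partial_r$ in $\mathcal L_0$ is invertible, so the radial derivatives follow inductively from $\mathcal L_0w=\mathcal L_Aw-(\mathcal L_A-\mathcal L_0)w$. For small $\varepsilon_s$, the term $C_s\|A\|_{C^1}\|w\|_s$ is absorbed. ∎

### 5.2 Proof of Theorem 1

Let $L$ and $\delta$ be as in Proposition 4.

*Linear decay.* We claim that there is an integer $n\ge4$ with the following property. If $Z$ is smooth, vanishes for $t\le0$, and satisfies $\mathcal L_0w=f$, $BZ=g$ for $t\le T$, then
$$\|e^{\delta t}W\|_{H^4(t<T)}\le C\big(\|e^{\delta t}f\|_{H^n(t<T)}+\|e^{\delta t}g\|_{H^n(t<T)}\big),\tag{5.2}$$
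with $C$ independent of $T$.

Extend $f,g$ smoothly past $T$, with compact support and comparable weighted norms. Solve for all time by (F1). By uniqueness, the solution agrees with $Z$ up to time $T$. Its Laplace transform exists for $\operatorname{Re}\tau>K$.

Expand in modes on $\hat\Sigma$, and split $v$ into its exact and coclosed parts for the metric at $r=1$. The coclosed part solves a forced transport equation with prescribed values at $r=1$, so it is estimated by direct integration. For W3 its divergence is put into $f_1$. The remaining components solve (2.1)–(2.2), and $\zeta$ is recovered from $\psi(1)$ and the data.

By Proposition 4, the inversion contour of each mode can be moved to $\operatorname{Re}\tau=-\delta$. Radial derivatives are bounded through the equations, at the cost of further powers of $N$. Plancherel's theorem and (3.1) give (5.2).

*Removing the upstream perturbation.* Upstream, all characteristic velocities have radial component bounded below by a positive constant. So after a fixed time $T_0$ the upstream flow is determined by the inlet data, and is steady.

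Choose $s$ so large that
$$\frac{n-3}{s-4}\,(K+\delta)\le\frac\delta4.\tag{5.3}$$
Apply (F2) on $[0,T_0+2]$, with data of size $\varepsilon$ in a sufficiently high Sobolev norm, and shift time by $T_0$. We obtain a solution of (5.1) with $\|W\|_{H^{s+1}([0,2])}\le C\varepsilon$.

*Bootstrap.* Suppose the solution exists on $[0,T]$, $T\ge2$, with
$$\|e^{\delta t}W\|_{H^4([0,T])}\le\varepsilon^{2/3}.\tag{5.4}$$
Then $\|W\|_{C^1}\le C\varepsilon^{2/3}$, since space-time has dimension at most four.

Let $\chi(t)$ be smooth, equal to $0$ for $t\le\frac12$ and to $1$ for $t\ge1$. Put $A=\chi(2t)W$. Then
$$\mathcal L_A(\chi w)=\chi'w,\qquad B(\chi Z)=\chi Q(W)+[B,\chi]Z.\tag{5.5}$$
The terms $\chi'w$ and $[B,\chi]Z$ are supported in $t\le1$ and are $O(\varepsilon)$ in $H^s$.

Apply Lemma 7. Both $|\chi Q(W)|_s$ and the square root of the last sum in the lemma are at most $C\varepsilon^{2/3}([\chi Z]_s+\varepsilon)$. So $[\chi Z]_s\le C\varepsilon$. On each unit interval in $[0,T]$ we thus have
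$$\|W\|_{H^4(I)}\le C\varepsilon^{2/3}e^{-\delta t_I},\qquad \|W\|_{H^s(I)}\le C\varepsilon e^{Kt_I}.$$
Interpolation and (5.3) give
$$\|W\|_{H^{n+1}(I)}\le C\varepsilon^{2/3}e^{-3\delta t_I/4}.$$

Consequently the quadratic terms $(\mathcal L_A-\mathcal L_0)(\chi w)$ and $\chi Q(W)$ are $O(\varepsilon^{4/3}e^{-3\delta t_I/2})$ in $H^n(I)$. Regard (5.5) as an equation for $\mathcal L_0$ and apply (5.2):
$$\|e^{\delta t}W\|_{H^4([0,T])}\le C\varepsilon+C\varepsilon^{4/3}.$$
For small $\varepsilon$ this strictly improves (5.4). By continuity and (F2), the solution is global and satisfies this bound for all $T$. Sobolev embedding gives the stated decay. ∎

### 5.3 Proof of Theorem 3

Keep the upstream flow steady. Every eigenvalue has real part at most $K_0$. Otherwise we could apply (F1), with weight $K_0$, to the mode multiplied by $\chi(t+j)$, and letting $j\to\infty$ would show that the mode vanishes.

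Let $\alpha_*$ be the supremum of the real parts of the eigenvalues. By Theorem 2, $0<\alpha_*\le K_0$ for large $r_e$. Choose an eigenvalue $\tau_0$ with $\alpha:=\operatorname{Re}\tau_0>\alpha_*/2$. Let $Z_{10}$ be a corresponding eigenfunction, taken real if $\tau_0$ is real. Its front component $\zeta_{10}$ is nonzero, because $\psi(1)=0$ forces the solution of (2.1)–(2.2) to vanish.

*An approximate solution.* Choose $J$ with $(J+1)\alpha>K$. We seek
$$Z_a=\sum_{1\le j+k\le J}Z_{jk}\,e^{(j\tau_0+k\bar\tau_0)t},\qquad Z_{kj}=\overline{Z_{jk}} .$$
Insert this into (5.1) and Taylor expand. For $j+k\ge2$, $Z_{jk}$ must solve the linear problem at $\tau=j\tau_0+k\bar\tau_0$, with sources built from earlier terms.

These sources are smooth and reflection-symmetric. They contain finitely many modes, because (5.1) is invariant under the translations or rotations of $\hat\Sigma$. Since $\operatorname{Re}\tau\ge2\alpha>\alpha_*$, each of these problems has a unique symmetric solution.

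The residuals $f_a=\mathcal L_{W_a}w_a$ and $g_a=BZ_a-Q(W_a)$ are then $O(e^{(J+1)\alpha t})$ as $t\to-\infty$, together with all their derivatives.

*The correction.* Put $Z_0=0$ and $A_j=W_a+W_j$, where $W_j$ is the vector $W$ associated with $Z_j$. Use (F1) to define $Z_{j+1}$ by
$$\mathcal L_{A_j}w_{j+1}=-(\mathcal L_{A_j}-\mathcal L_{W_a})w_a-\chi(t+j)f_a,$$
$$BZ_{j+1}=Q(A_j)-Q(W_a)-\chi(t+j)g_a .$$
All iterates are smooth and symmetric, and vanish in the past.

Fix $s\ge6$ and work on $(-\infty,T]$. Suppose $[Z_j]_s\le1$. Then, as $T\to-\infty$, the quantity $\sup_I\|A_j\|_{H^s(I)}$ and the weighted $H^s$ norms of both right sides tend to zero, uniformly in $j$. Lemma 7 gives $[Z_{j+1}]_s\le1$ once $T\le T_s$, for some $T_s$. So this bound holds for all $j$.

The differences satisfy
$$\mathcal L_{A_j}(w_{j+1}-w_j)=-(\mathcal L_{A_j}-\mathcal L_{A_{j-1}})(w_a+w_j)-\big(\chi(t+j)-\chi(t+j-1)\big)f_a,$$
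and the analogous boundary equation. After decreasing $T_s$, (F1) gives
$$[Z_{j+1}-Z_j]_0\le\tfrac12[Z_j-Z_{j-1}]_0+Ce^{-((J+1)\alpha-K)j}.$$
So $Z_j\to Z_\infty$ with $[Z_\infty]_s\le1$, and $Z=Z_a+Z_\infty$ solves (5.1).

By uniqueness in (F1), the iterates do not depend on $s$ or $T$. Hence $Z_\infty=O(e^{Kt})$ in every $H^s$ as $t\to-\infty$. By (F2), $Z$ is smooth on $(-\infty,T_6]$, and so its time slices are admissible. Finally,
$$\zeta(t)=2\operatorname{Re}(e^{\tau_0t}\zeta_{10})+O(e^{2\alpha t})$$
is not identically zero. A translation in time completes the proof. ∎
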